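\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\clip}{clip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}

\title{Polylogarithmic Hardness for Almost Bipartite Graphs\\ using a Gaussian Short Code}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how large an independent set can be found in a graph that can be colored with few colors once a small fraction of its vertices is deleted. Dinur, Harsha, Srinivasan and Varma~[{\em STACS}, 2015] showed, under a strengthening of the Unique Games Conjecture, that fractional size $2^{-\poly(\log\log N)}$ is out of reach in almost $3$-colorable graphs on $N$ vertices.

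Our first result removes the conjecture, replaces three colors by two, and improves the exponent exponentially. For some $a,b>0$, it is quasi-NP-hard to distinguish graphs that become bipartite on deleting a $(\log N)^{-a}$ fraction of the vertices from graphs with no independent set of fractional size $2^{-(\log N)^b}$.

Our second result follows from the first. For every $c<1/16$, it is quasi-NP-hard to approximate Odd Cycle Transversal and Min 2CNF Deletion within $(\log N)^c$, and Vertex Cover within $2-(\log N)^{-c}$. Semidefinite programming achieves the exponent $1/2$ for all three problems, so these bounds have the right form. The only hardness results we use are the PCP theorem and parallel repetition.
\end{abstract}

\section{Introduction}

A long code has exponential length, and this limits what a reduction built on it can say about super-constant approximation factors. The low-degree long code of Barak et al.~\cite{BGHMRS} eased this limit for hypergraph coloring~\cite{GHHSV}, where it led to hardness factors of the form $2^{(\log N)^{\Omega(1)}}$~\cite{KS}. Dinur, Harsha, Srinivasan and Varma~\cite{DHSV} carried the method over to graphs, but there it needs an unproved quantitative form of the Unique Games Conjecture and gives much weaker bounds.

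In this paper we use a different short code, which can be composed directly with ordinary Label Cover. We obtain the following. (1) Finding an independent set of fractional size $2^{-(\log N)^{\Omega(1)}}$ is hard even in almost bipartite graphs (Corollary~\ref{cor:is}). (2) The polylogarithmic terms in the best known algorithms for Odd Cycle Transversal, Min 2CNF Deletion and Vertex Cover cannot be removed (Corollary~\ref{cor:apps}).

\subsection{Independent sets in almost colorable graphs}

Dinur, Mossel and Regev~\cite{DMR} derived from the Unique Games Conjecture~\cite{Khot} that independent sets of constant fractional size are hard to find in almost $3$-colorable graphs. Bansal and Khot~\cite{BK} did the same for almost bipartite graphs. A recent preprint of OpenAI~\cite{OAIugc} proves the conjecture, with constant parameters. For exactly $3$-colorable graphs, hardness of coloring with any constant number of colors is also now known~\cite{FMW,OAIcol}.

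Sub-constant sizes were studied by Dinur and Shinkar~\cite{DS} and then in~\cite{DHSV}, in both cases conditionally. The latter paper shows the following.

\begin{theorem}[\cite{DHSV}, informal]\label{thm:dhsv}
Assume a version of the Unique Games Conjecture with linear constraints and sub-constant soundness. Then no polynomial time algorithm finds an independent set of fractional size $2^{-\poly(\log\log N)}$ in every almost $3$-colorable graph on $N$ vertices.
\end{theorem}

Our main theorem is a reduction from 3SAT in which the logarithm of the output size is polynomial in $\log(1/\delta)$, where $\delta$ is the fractional size of the independent set to be excluded.

\begin{theorem}\label{thm:main}
There is a deterministic reduction that takes a 3SAT formula $\varphi$ of size $n$ and parameters $0<\delta\le t\le 1/16$, both powers of two, and outputs a simple unweighted graph $\cG$ such that
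\begin{itemize}
\item if $\varphi$ is satisfiable, then $\cG$ has two disjoint independent sets, each of fractional size $1/2-O(t)$;
\item if $\varphi$ is unsatisfiable, then $\cG$ has no independent set of fractional size $\delta$.
\end{itemize}
The running time, and hence the size of $\cG$, is at most
\[
\exp\Big(O\big(t^{-16}\log^{18}(1/\delta)+t^{-12}\log^{13}(1/\delta)\log n\big)\Big).
\]
\end{theorem}

We call a task \emph{quasi-NP-hard} if a polynomial time algorithm for it would put NP in $\mathrm{DTIME}(2^{O(\log^4 n)})$.

\begin{corollary}\label{cor:is}
Let $a,b>0$ satisfy $16a+18b<1$. It is quasi-NP-hard to distinguish the following cases for a graph on $N$ vertices.
\begin{itemize}
\item YES Case: Deleting a $(\log N)^{-a}$ fraction of the vertices leaves a bipartite graph.
\item NO Case: There is no independent set of fractional size $2^{-(\log N)^b}$.
\end{itemize}
\end{corollary}

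A bipartite graph is $3$-colorable, so this gives a much stronger conclusion than Theorem~\ref{thm:dhsv} from a standard complexity assumption. The deleted fraction cannot be made much smaller. For $a>1/2$, the algorithm of~\cite{ACMM} finds in the YES case an induced bipartite subgraph on $(1-o(1))N$ vertices.

\subsubsection{Application to deletion problems and vertex cover}

\emph{Odd Cycle Transversal} asks for the fewest vertices whose deletion makes a graph bipartite. \emph{Min 2CNF Deletion} asks for the fewest clauses whose deletion makes a 2CNF formula satisfiable; it was one of the first applications of the Unique Games Conjecture~\cite{Khot}. Agarwal, Charikar, Makarychev and Makarychev~\cite{ACMM} gave an $O(\sqrt{\log N})$ approximation for the second problem, and hence for the first. The Unique Games Conjecture rules out constant factors for both~\cite{Khot,BK}. A quantitative strengthening of it rules out a power of $\log\log N$ for Min 2CNF Deletion~\cite{CKKRS}.

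For Vertex Cover, Karakostas~\cite{Kar} achieves the factor $2-\Omega(1/\sqrt{\log N})$. Every fixed factor below $2$ is NP-hard. This was derived from the Unique Games Conjecture by Khot and Regev~\cite{KR} and is proved in~\cite{OAIvc}.

\begin{corollary}\label{cor:apps}
For every $c<1/16$, it is quasi-NP-hard to approximate
\begin{enumerate}
\item Odd Cycle Transversal within a factor $(\log N)^c$;
\item Min 2CNF Deletion within a factor $(\log N)^c$;
\item Vertex Cover within a factor $2-(\log N)^{-c}$.
\end{enumerate}
Here $N$ is the number of vertices or variables.
\end{corollary}

We know of no earlier hardness result of this strength for any of the three problems. We have not optimized the exponent $1/16$, and whether $1/2$ is the truth remains open. Our results say nothing about exactly $3$-colorable graphs, or about deleting edges to make a graph bipartite.

\subsection{The Gaussian short code}

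Encode each label $x$ by a unit vector $\chi(x)\in\R^s$, so that distinct labels get almost orthogonal vectors. The dimension $s$ can be logarithmic in the number of labels. A Gaussian vector $c\in\R^s$ then describes the function $x\mapsto\ip{c}{\chi(x)}$. These functions play the role of the low-degree polynomials in~\cite{DHSV}.

A vertex of $\cG$ consists of $m$ \emph{blocks}. Block $i$ holds a question $q_i$ and a vector $c_i$, and every two blocks hold the two ends of a Label Cover edge of their own. A satisfying labeling gives an answer $x_i$ to each question, and it assigns the vertex the value
\[
\frac1{\sqrt m}\sum_{i=1}^m\ip{c_i}{\chi(x_i)},
\]
with each term truncated to $[-1,1]$. Two kinds of change hardly affect this value. We may replace a few blocks altogether. We may also perturb all the $c_i$, provided that the total effect is small on every \emph{consistent} family of answers. Two vertices are adjacent if one is obtained from the negation of the other by such changes. The sign of the value is then a proper $2$-coloring, except where the value is near zero.

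An unsatisfiable instance forces a dilemma. Suppose each answer is chosen by looking at both ends of the edges. Then replacing one block changes the answers of all the others. Suppose instead that the answers are chosen without looking at the other ends. Then they are pairwise inconsistent, so we can perturb every block at its chosen answer while hardly affecting any consistent family. Theorem~\ref{thm:even} turns this into a proof for arbitrary independent sets, by reading the answers from a gradient.

Several ingredients come from earlier work. A system of provers with one edge for each pair was used by Chuzhoy and Naor~\cite{CN}. Encodings by real linear functions of Gaussian vectors appear in Khot and Moshkovitz~\cite{KM}. The preprint~\cite{OAIcol} defines a coloring instance from a pseudometric and an involution, and studies an independent set through the distance to it; we do the same. The identity in Lemma~\ref{lem:hermite} is standard in Gaussian analysis~\cite{NP}. For constant $t$ and $\delta$, Theorem~\ref{thm:main} follows from~\cite{BK,OAIugc}, and we claim only the dependence on these parameters. We have seen only the statement of~\cite{OAIvc}, whose proof may share ideas with ours.

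\section{Preliminaries}

We write $|v|$ for the Euclidean norm of a vector and $\|F\|$ for the $L^2$ norm of a function. Logarithms are to base $2$.

\subsection{Label Cover}

\begin{definition}[Label Cover]
An instance $G=(U,V,E,\Sigma,\{\pi_e\}_{e\in E})$ is a bipartite multigraph $(U,V,E)$ with a map $\pi_e:\Sigma\to\Sigma$ for each edge. A labeling $\sigma:U\cup V\to\Sigma$ satisfies $e=(u,v)$ if $\pi_e(\sigma(u))=\sigma(v)$. The largest fraction of edges satisfied by a labeling is denoted by $\val(G)$.
\end{definition}

\begin{theorem}[\cite{AS,ALMSS,Raz}]\label{thm:raz}
Given a 3SAT formula $\varphi$ of size $n$ and an integer $k\ge1$, one can construct in time $n^{O(k)}$ a Label Cover instance $G$ with $|\Sigma|=2^{O(k)}$ such that $\val(G)=1$ if $\varphi$ is satisfiable and $\val(G)\le2^{-k}$ otherwise.
\end{theorem}

\subsection{Almost orthogonal codes}

\begin{lemma}\label{lem:code}
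Let $\Gamma$ be a finite set with $|\Gamma|\ge2$ and let $r\ge1$. In time $\poly(|\Gamma|,r)$ one can construct rational unit vectors $\chi(x)\in\R^s$ for $x\in\Gamma$, with $s=O(r^2\log|\Gamma|)$, such that for every $g\in\R^s$ the list
\[
L(g)=\{x\in\Gamma:\ |\ip{g}{\chi(x)}|>|g|/\sqrt r\}
\]
has fewer than $2r$ elements.
\end{lemma}

\begin{proof}
Take $s$ to be a perfect square. By Hoeffding's inequality, random vectors in $\{\pm1/\sqrt s\}^s$ have all pairwise inner products at most $1/(2r)$ in absolute value, with positive probability. The method of conditional expectations finds such vectors.

The list $L(0)$ is empty, so let $|g|=1$ and $l=|L(g)|\ge1$. With a suitable choice of signs,
\[
\frac{l}{\sqrt r}<\Big\langle g,\sum_{x\in L(g)}\pm\chi(x)\Big\rangle\le\Big(l+\frac{l^2}{2r}\Big)^{1/2}.
\]
Squaring gives $l<2r$.
\end{proof}

\subsection{Hermite analysis}\label{sec:hermite}

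Let $Q$ be a finite probability space, and let $\Omega=Q\times(\R^s)^m$. We write its points as $\omega=(q,c)$ with $c=(c_1,\dots,c_m)$. Under the measure $\mu$ on $\Omega$, the vector $c$ is a standard Gaussian independent of $q$. We write $\mathbb E_c$ for averaging over $c$ alone, and $\nabla_i$ for the gradient with respect to $c_i$.

Every $F\in L^2(\mu)$ has an expansion $F=\sum_\alpha\widehat F_\alpha(q)H_\alpha(c)$ in orthonormal Hermite polynomials, where $\alpha=(\alpha_1,\dots,\alpha_m)\in(\mathbb Z_{\ge0}^s)^m$. Let $\deg_i\alpha$ be the sum of the entries of $\alpha_i$, and let $\deg\alpha=\sum_i\deg_i\alpha$. Define
\[
\Lambda_iF=\sum_{\alpha\ne0}\frac{\deg_i\alpha}{\deg\alpha}\,\widehat F_\alpha H_\alpha,
\qquad
W_iF=\sum_{\alpha\ne0}\frac1{\deg\alpha}\,\widehat F_\alpha\,\nabla_iH_\alpha .
\]
Thus $\Lambda_iF$ is real valued and $W_iF$ takes values in $\R^s$.

\begin{lemma}\label{lem:hermite}
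Let $F,F'\in L^2(\mu)$.
\begin{enumerate}
\item The operators $\Lambda_i$ are positive semidefinite, and $\sum_i\ip{F}{\Lambda_iF}=\|F-\mathbb E_cF\|^2\le\|F\|^2$.
\item $\E|W_iF|^2\le\ip{F}{\Lambda_iF}$.
\item If $F$ is Lipschitz in $c$, then $\E\ip{\nabla_iF}{W_iF'}=\ip{F}{\Lambda_iF'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from Parseval's identity. For the others, recall that $\E\ip{\nabla_iH_\alpha}{\nabla_iH_\beta}$ equals $\deg_i\alpha$ if $\alpha=\beta$, and is zero otherwise. Hence
\[
\E|W_iF|^2=\sum_{\alpha\ne0}\frac{\deg_i\alpha}{(\deg\alpha)^2}\,\E\widehat F_\alpha^2\le\ip{F}{\Lambda_iF}.
\]
A Lipschitz function is differentiable almost everywhere, and its gradient is $\nabla_iF=\sum_\alpha\widehat F_\alpha\nabla_iH_\alpha$ in $L^2$. This gives the third item.
\end{proof}

\section{The Gaussian Product of a Label Cover Instance}\label{sec:product}

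Fix a Label Cover instance $G$ and an integer $\lambda\ge1$, and set
\[
r=400\lambda^2,\qquad m=r^3 .
\]

\begin{definition}[Questions and answers]
For every pair $i<j$ in $[m]$, choose an independent uniformly random edge $e_{ij}=(u,v)\in E$, and put $q_i(j)=u$ and $q_j(i)=v$. The \emph{question} of block $i$ is $q_i=(q_i(j))_{j\ne i}$. Let $Q$ be the set of tuples $q=(q_1,\dots,q_m)$ that can arise, with the resulting distribution.

An \emph{answer} for block $i$ is a tuple $x_i=(x_i(j))_{j\ne i}$ of labels, which we view as an element of $\Gamma=\Sigma^{m-1}$. For $i<j$, the answers $x_i$ and $x_j$ are \emph{consistent} for $q$ if $\pi_e(x_i(j))=x_j(i)$ for every edge $e$ joining $q_i(j)$ to $q_j(i)$. A \emph{consistent family} $x$ for $q$ consists of a set $\dom x\subseteq[m]$ and pairwise consistent answers $(x_i)_{i\in\dom x}$.
\end{definition}

Whether $x$ is consistent depends only on the questions of the blocks in $\dom x$.

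Let $\chi:\Gamma\to\R^s$ be given by Lemma~\ref{lem:code}, and let $(\Omega,\mu)$ be as in Section~\ref{sec:hermite}. We call $(q_i,c_i)$ the $i$-th \emph{block} of $\omega=(q,c)$. The \emph{negation} of $\omega$ is $\bar\omega=(q,-c)$. Negation preserves $\mu$.

\begin{definition}[Distance]
For $\omega=(q,c)$ and $\omega'=(q',c')$, let $D=\{i:q_i\ne q_i'\}$ and
\[
d(\omega,\omega')=\frac1{\sqrt m}\Big(2|D|+\max_x\sum_{i\in\dom x}\min\big\{2,\ |\ip{c_i-c_i'}{\chi(x_i)}|\big\}\Big).
\]
The maximum is over the consistent families $x$ for $q$ (equivalently, for $q'$) with $\dom x\cap D=\emptyset$. For $\Delta\in(\R^s)^m$, let
\[
N_q(\Delta)=\frac1{\sqrt m}\max_x\sum_{i\in\dom x}|\ip{\Delta_i}{\chi(x_i)}|,
\]
where $x$ ranges over all consistent families for $q$.
\end{definition}

\begin{lemma}\label{lem:metric}
The function $d$ is a pseudometric, and $d(\bar\omega,\bar\omega')=d(\omega,\omega')$. Moreover,
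\begin{enumerate}
\item if $\omega$ and $\omega'$ have the same blocks outside $B\subseteq[m]$, then $d(\omega,\omega')\le2|B|/\sqrt m$;
\item $d\big((q,c),(q,c+\Delta)\big)\le N_q(\Delta)\le|\Delta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every block contributes at most $2$ to $\sqrt m\,d$, and a block shared by both points contributes $0$. This gives the first item. The second follows from the definitions and $\sum_i|\Delta_i|\le\sqrt m\,|\Delta|$. Symmetry and invariance under negation are immediate.

For the triangle inequality, take three points $\omega^1,\omega^2,\omega^3$. Let $D_{12},D_{23},D_{13}$ be the sets on which their questions differ, and let $D^*=D_{12}\cup D_{23}\supseteq D_{13}$. Let $x$ attain the maximum in $d(\omega^1,\omega^3)$. The blocks in $D^*$ contribute at most $2|D^*|\le2|D_{12}|+2|D_{23}|$ to $\sqrt m\,d(\omega^1,\omega^3)$. Outside $D^*$ the three questions agree, so the restriction of $x$ to these blocks is allowed in both of the other maxima. The remaining terms are therefore bounded using the subadditivity of $y\mapsto\min\{2,|y|\}$.
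\end{proof}

A satisfying labeling gives an odd Lipschitz function that is rarely close to zero.

\begin{lemma}\label{lem:honest}
If $\val(G)=1$, there is a function $h:\Omega\to\R$ such that
\begin{enumerate}
\item $h(\bar\omega)=-h(\omega)$ and $|h(\omega)-h(\omega')|\le d(\omega,\omega')$ for all $\omega,\omega'$;
\item $\Pr_\mu[\,|h|\le t\,]=O(t+1/\sqrt m)$ for all $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ satisfy every edge, and put $x_i(j)=\sigma(q_i(j))$. The answer $x_i$ depends only on $q_i$, and these answers are pairwise consistent. Let $\clip(y)$ be the point of $[-1,1]$ nearest to $y$, and define
\[
h(q,c)=\frac1{\sqrt m}\sum_{i=1}^m\clip\big(\ip{c_i}{\chi(x_i)}\big).
\]
The first item holds because $\clip$ is odd and $|\clip(y)-\clip(y')|\le\min\{2,|y-y'|\}$. For fixed $q$, the summands are independent copies of $\clip(g)$ for a standard Gaussian $g$. So the second item follows from the Berry--Esseen theorem.
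\end{proof}

\section{Lipschitz Functions are Almost Even}

We now show that nothing of this kind exists when $\val(G)$ is small. To treat sets of very small measure, we work with functions whose logarithm is Lipschitz.

\begin{theorem}\label{thm:even}
Let $\val(G)\le\delta/r^7$. Let $F:\Omega\to(0,1]$ satisfy $\|F\|^2\ge\delta/2$ and
\begin{equation}\label{eq:lip}
F(\omega')\le e^{\lambda d(\omega,\omega')}F(\omega)\qquad\text{for all }\omega,\omega'\in\Omega .
\end{equation}
Then $\E F(\omega)F(\bar\omega)\ge\|F\|^2/2$.
\end{theorem}

Fix such an $F$ for the rest of the section. By \eqref{eq:lip} and Lemma~\ref{lem:metric}, it is Lipschitz in $c$.

For $B\subseteq[m]$, let $P_B$ be the conditional expectation given the blocks outside $B$. Since $q$ and $c$ are independent, for every $F'\in L^2(\mu)$ we have
\begin{equation}\label{eq:PB}
P_BF'=\sum_{\alpha:\ \alpha_j=0\ \forall j\in B}\E\big[\widehat{F'}_\alpha\ \big|\ (q_j)_{j\notin B}\big]\,H_\alpha .
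\end{equation}
Hence $P_B$ is an orthogonal projection that commutes with every $\Lambda_i$. Writing $F_B=F-P_BF$, we get
\begin{equation}\label{eq:split}
\ip{F}{\Lambda_iP_BF}=\ip{P_BF}{\Lambda_iP_BF}=\ip{F}{\Lambda_iF}-\ip{F_B}{\Lambda_iF_B}.
\end{equation}

\begin{definition}[Blind direction]
Let $\cP$ be a partition of $[m]$ into groups of size $r$. Let $B_i$ be the set of the other $r-1$ members of the group containing $i$. The \emph{blind direction} $\Delta^\cP:\Omega\to(\R^s)^m$ is given by
\[
\Delta^\cP_i=W_iP_{B_i}F .
\]
\end{definition}

By \eqref{eq:PB}, the vector $\Delta_i^\cP$ does not depend on the blocks in $B_i$. The theorem follows from two estimates on the derivative of $F$ in this direction. The first uses that replacing $r-1$ blocks is a short move. The second uses that $\val(G)$ is small.

\begin{lemma}\label{lem:lower}
For some partition $\cP$, we have $\E\ip{\nabla F}{\Delta^\cP}\ge\|F-\mathbb E_cF\|^2-0.03\,\|F\|^2$.
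\end{lemma}

\begin{lemma}\label{lem:upper}
For every partition $\cP$, we have $\E\ip{\nabla F}{\Delta^\cP}\le0.2\,\|F\|^2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
The two lemmas give $\|F-\mathbb E_cF\|^2\le\|F\|^2/4$. The function $(F(\omega)-F(\bar\omega))/2$ is the odd part of $F-\mathbb E_cF$, so its squared norm is also at most $\|F\|^2/4$. That squared norm equals $\big(\|F\|^2-\E F(\omega)F(\bar\omega)\big)/2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lower}}

Let $|B|=r-1$. If $\omega$ and $\omega'$ have the same blocks outside $B$, then by Lemma~\ref{lem:metric},
\[
\lambda\,d(\omega,\omega')\le\frac{2\lambda r}{\sqrt m}=\frac{2\lambda}{\sqrt r}=\frac1{10}.
\]
So \eqref{eq:lip} gives $|F_B|\le(e^{1/10}-1)F$ pointwise, and hence
\begin{equation}\label{eq:stable}
\|F_B\|^2\le0.012\,\|F\|^2 .
\end{equation}

By Lemma~\ref{lem:hermite} and \eqref{eq:split}, every partition $\cP$ satisfies
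\[
\E\ip{\nabla F}{\Delta^\cP}=\sum_i\ip{F}{\Lambda_iP_{B_i}F}=\|F-\mathbb E_cF\|^2-\sum_i\ip{F_{B_i}}{\Lambda_iF_{B_i}}.
\]
Choose $\cP$ uniformly at random, and let $B$ be a uniformly random subset of $[m]$ of size $r-1$. Then $B_i$ is distributed as $B$ conditioned on the event $i\notin B$, which has probability at least $1/2$. Since $\Lambda_i$ is positive semidefinite,
\[
\E_\cP\sum_i\ip{F_{B_i}}{\Lambda_iF_{B_i}}\le2\E_B\sum_i\ip{F_B}{\Lambda_iF_B}\le2\E_B\|F_B\|^2\le0.024\,\|F\|^2 .
\]
The last two steps use Lemma~\ref{lem:hermite} and \eqref{eq:stable}. Some partition does at least as well as the average. \qed

\subsection{Proof of Lemma~\ref{lem:upper}}

Write $\Delta=\Delta^\cP$. By Lemma~\ref{lem:hermite} and \eqref{eq:split},
\begin{equation}\label{eq:norm}
\E|\Delta|^2\le\sum_i\ip{P_{B_i}F}{\Lambda_iP_{B_i}F}\le\sum_i\ip{F}{\Lambda_iF}\le\|F\|^2 .
\end{equation}
For every vector $v\in(\R^s)^m$ and every $\theta>0$, \eqref{eq:lip} and Lemma~\ref{lem:metric} give
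\[
F(q,c+\theta v)\le e^{\lambda\theta N_q(v)}F(q,c).
\]
Let $\theta\to0$ at a point where $F$ is differentiable, and take $v=\Delta(q,c)$. This shows that
\begin{equation}\label{eq:dual}
\ip{\nabla F}{\Delta}\le\lambda F\,N_q(\Delta)\qquad\text{almost everywhere.}
\end{equation}

Consider the lists $L(\Delta_i)$ of Lemma~\ref{lem:code}. Let $\mathcal B$ be the event that, for some $i<j$ in the same group, an answer in $L(\Delta_i)$ is consistent with an answer in $L(\Delta_j)$.

\begin{lemma}\label{lem:rare}
$\Pr[\mathcal B]\le2\delta/r$.
\end{lemma}

\begin{proof}
Fix $i<j$ in the same group. Condition on $c$ and on all the sampled edges except $e_{ij}=(u,v)$, which remains uniform in $E$. The vertex $u$ is given only to block $i$, and $v$ only to block $j$. The vector $\Delta_i$ does not depend on block $j$, so $L(\Delta_i)$ is now a function of $u$ alone. Likewise $L(\Delta_j)$ is a function of $v$ alone.

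Fix an order on $\Gamma$. For $p,p'\in[2r]$, define a labeling of $G$ as follows. Give $u$ the label $x_i(j)$, where $x_i$ is the $p$-th element of $L(\Delta_i)$. Give $v$ the label $x_j(i)$, where $x_j$ is the $p'$-th element of $L(\Delta_j)$. Use an arbitrary label if a list is too short.

If the two lists contain consistent answers, then one of these $4r^2$ labelings satisfies $e_{ij}$. This has probability at most $4r^2\val(G)$. There are at most $mr/2$ pairs $i<j$ in the same group, so
\[
\Pr[\mathcal B]\le2mr^3\val(G)=2r^6\val(G)\le2\delta/r .\qedhere
\]
\end{proof}

Suppose that $\mathcal B$ does not occur, and let $x$ be a consistent family for $q$. Each of the $m/r$ groups contains at most one $i\in\dom x$ with $x_i\in L(\Delta_i)$. Let $J$ be the set of these $i$. By Cauchy--Schwarz,
\[
\sum_{i\in\dom x}|\ip{\Delta_i}{\chi(x_i)}|\le\sum_{i\in J}|\Delta_i|+\frac1{\sqrt r}\sum_{i=1}^m|\Delta_i|\le2\sqrt{m/r}\;|\Delta| .
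\]
Thus $N_q(\Delta)\le2|\Delta|/\sqrt r$ outside $\mathcal B$. On $\mathcal B$ we use $N_q(\Delta)\le|\Delta|$ and $F\le1$. Combining these bounds with \eqref{eq:dual}, Cauchy--Schwarz and \eqref{eq:norm} gives
\[
\E\ip{\nabla F}{\Delta}\le\frac{2\lambda}{\sqrt r}\,\|F\|^2+\lambda\sqrt{\Pr[\mathcal B]}\;\|F\| .
\]
We have $2\lambda/\sqrt r=1/10$. By Lemma~\ref{lem:rare},
\[
\lambda\sqrt{\Pr[\mathcal B]}\le\lambda\sqrt{2\delta/r}=\frac{\sqrt{\delta/2}}{10}\le\frac{\|F\|}{10}.
\]
The lemma follows. \qed

\section{Hardness for Almost Bipartite Graphs}

We now turn the space $\Omega$ into a finite graph. Given $\varphi$, $t$ and $\delta$, set
\[
\lambda=\frac2t\log\frac4\delta,\qquad k=\Big\lceil\log\frac{r^7}\delta\Big\rceil,
\]
with $r=400\lambda^2$ and $m=r^3$ as before. Let $G$ be the instance from Theorem~\ref{thm:raz}, and form $\Omega$ as in Section~\ref{sec:product}.

\paragraph{Rounding the Gaussian.} Let $\eta=t\delta/(8ms)$ and $K=\lceil100\,\eta^{-5/2}\rceil$. Cut $\R$ into $K$ intervals of equal Gaussian measure. Let $z_l$ be a rational number within $\eta/2$ of the median of the $l$-th interval, chosen so that $z_{K+1-l}=-z_l$.

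A standard Gaussian lies outside $[-2/\sqrt\eta,2/\sqrt\eta]$ with probability at most $\eta/4$. At most $8\eta^{-3/2}+2$ of the intervals meeting this range are longer than $\eta/2$, and together they have measure at most $\eta/2$. So replacing a Gaussian by the point $z_l$ of its interval moves it by at most $\eta$, except with probability $\eta$.

\paragraph{The graph.} The vertex set of $\cG$ is
\[
E^{\binom m2}\times[K]^{ms}\times[K].
\]
The first entry of a vertex determines a tuple $q\in Q$. The second determines a vector $c\in\{z_1,\dots,z_K\}^{ms}$. We call $\omega=(q,c)$ the \emph{location} of the vertex. The third entry only makes $K$ copies, which lets us avoid loops. Two distinct vertices with locations $\omega$ and $\omega'$ are adjacent if
\[
d(\omega,\bar\omega')\le t .
\]
This relation is symmetric by Lemma~\ref{lem:metric}.

Round all $ms$ coordinates of a point $\omega\sim\mu$. The result $\omega^*$ is distributed as the location of a uniformly random vertex. By a union bound and Lemma~\ref{lem:metric},
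\begin{equation}\label{eq:round}
\Pr\big[\,d(\omega,\omega^*)>t/8\,\big]\le\delta/8 .
\end{equation}

\begin{lemma}[Completeness]\label{lem:complete}
If $\varphi$ is satisfiable, then $\cG$ has two disjoint independent sets, each of fractional size $1/2-O(t)$.
\end{lemma}

\begin{proof}
Take $h$ from Lemma~\ref{lem:honest}. Adjacent vertices have locations with $|h(\omega)+h(\omega')|\le t$. So the vertices with $h>t/2$ form an independent set, and so do those with $h<-t/2$. The two sets have equal size, because $h$ is odd and the points $z_l$ are symmetric. By \eqref{eq:round}, the fraction of vertices in neither set is at most
\[
\Pr_\mu[\,|h|\le t\,]+\delta/8=O(t),
\]
since $1/\sqrt m\le t$ and $\delta\le t$.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If $\varphi$ is unsatisfiable, then $\cG$ has no independent set of fractional size $\delta$.
\end{lemma}

\begin{proof}
Suppose that $I$ is an independent set of fractional size at least $\delta$. If a vertex has a location with $d(\omega,\bar\omega)\le t$, then its $K$ copies form a clique. Removing all such vertices from $I$ therefore loses fractional size at most $1/K\le\delta/4$.

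Let $S$ be the set of locations of the remaining vertices of $I$. Then $d(\omega_1,\bar\omega_2)>t$ for all $\omega_1,\omega_2\in S$, whether or not they are distinct. By the triangle inequality and invariance under negation,
\begin{equation}\label{eq:far}
d(\omega,S)+d(\bar\omega,S)>t\qquad\text{for every }\omega\in\Omega .
\end{equation}

Define
\[
F(\omega)=\exp\big(-\lambda\max\{0,\ d(\omega,S)-t/8\}\big).
\]
This function satisfies \eqref{eq:lip}. By \eqref{eq:round}, it equals $1$ with probability at least $3\delta/4-\delta/8$, so $\|F\|^2\ge\delta/2$. Also $\val(G)\le2^{-k}\le\delta/r^7$. Theorem~\ref{thm:even} now gives $\E F(\omega)F(\bar\omega)\ge\delta/4$. But by \eqref{eq:far}, every $\omega$ has
\[
F(\omega)F(\bar\omega)\le e^{-3\lambda t/4}\le(\delta/4)^{3/2}<\delta/4 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to bound the running time. Write $\kappa=\log(1/\delta)$. Since $\delta\le t$, we have
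\[
r=O(t^{-2}\kappa^2),\qquad k=O(\kappa),\qquad s=O(r^2mk)=O(r^5\kappa),\qquad\log K=O(\kappa).
\]
The number $N$ of vertices therefore satisfies
\[
\log N=O(m^2k\log n+ms\log K)=O(r^6\kappa\log n+r^8\kappa^2),
\]
which is the stated bound. The code takes time $2^{O(mk)}$ to construct, and the points $z_l$ take time $\poly(K)$. A distance between two locations is a rational number, and it is computed exactly by trying all $(|\Gamma|+1)^m=2^{O(m^2k)}$ families of answers. All of this fits within the same bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:is}]
Let $\ell=\log^4n$ and $\delta=2^{-\lceil\ell^b\rceil}$. Choose a power of two $t=\Theta(\ell^{-a})$ small enough that the two sets in Lemma~\ref{lem:complete} miss at most an $\ell^{-a}$ fraction of the vertices. For large $n$ we have $\delta\le t\le1/16$. The logarithm of the running time is
\[
O\big(\ell^{16a+18b}+\ell^{12a+13b+1/4}\big)=o(\ell),
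\]
because $12a+13b\le\frac34(16a+18b)<\frac34$. In particular $\log N\le\ell$ for large $n$. Hence $\ell^{-a}\le(\log N)^{-a}$ and $\delta\le2^{-(\log N)^b}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
We may assume $c>0$. Choose $a\in(c,1/16)$ and $b>0$ with $16a+18b<1$, and use the graph $\cG$ of the preceding proof.

For Odd Cycle Transversal, the optimum is at most $\ell^{-a}N$ in the YES case. In the NO case, an induced bipartite subgraph has at most $2\delta N$ vertices, so the optimum is at least $N/2$. The ratio is at least $\ell^a/2$, which exceeds $(\log 2N)^c$ for large $n$.

For Min 2CNF Deletion, introduce variables $y_v$ and $y'_v$ and the clause $y_v\vee y'_v$ for each vertex $v$. For each edge $uv$, add the clauses $\neg y_u\vee\neg y_v$ and $\neg y'_u\vee\neg y'_v$. If an edge clause is violated, setting one of its variables to false repairs it and violates at most one new clause, which is a vertex clause. So some optimal assignment satisfies all edge clauses. Such an assignment is a pair of independent sets, and it violates one clause for each vertex that lies in neither. The optimum thus equals that of Odd Cycle Transversal on $\cG$, and the formula has $2N$ variables.

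For Vertex Cover, the optimum is at most $(1+\ell^{-a})N/2$ in the YES case and at least $(1-\delta)N$ in the NO case. The ratio is at least $2-2\ell^{-a}-2\delta$, which exceeds $2-(\log N)^{-c}$ for large $n$.
\end{proof}

\end{document}
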